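\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\title[Replica Symmetry Breaking in Finite Dimensions]{Replica Symmetry Breaking in a Nearest-Neighbor Spin Glass in Three and More Dimensions}
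\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the lattice random energy model, a nearest-neighbor spin glass on $\Z^d$ in which the spins take $q$ values and each edge carries an independent Gaussian energy for each pair of values. For every $d\ge 3$ and every sufficiently large fixed $q$, we prove that the model has a glass transition at positive temperature. On a large torus, the overlap of two samples is close to $0$ or to $1$ at every temperature. At high temperature only the first alternative occurs. At low temperature both occur, with probabilities close to those of the one-step Parisi ansatz. On $\Z^d$, the Gibbs measure is unique at high temperature and non-unique at all low temperatures, and there are infinitely many pure states on an interval of temperatures. This shows that replica symmetry breaking can occur in a short-range spin glass in finite dimension, and in particular in dimension three.
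\end{abstract}

\maketitle

\section{Introduction}

Spin glasses were first modeled by Edwards and Anderson \cite{EA} as lattice systems with independent, symmetrically distributed, nearest-neighbor interactions. Most of what has been proved since concerns their mean-field versions. There, the Gibbs measure splits at low temperature into many states that no symmetry relates, and the overlap of two samples stays random in the limit of large volume. This is called replica symmetry breaking (RSB). Whether it can happen with short-range interactions in finite dimension is a long-standing question, on which physical theories disagree \cite{FH,NS}. The same question is central to the theory of structural glasses, where one asks whether the discontinuous, or ``random first-order,'' transition of mean-field theory can survive in three dimensions \cite{KTW,BB,AB}.

One way to bring mean-field theory to a lattice system is to keep its geometry and give each site a large number $N$ of degrees of freedom. M\'ezard and Parisi \cite{MP} did this for elastic manifolds. Ben Arous and Kivimae \cite{BK} recently carried it out rigorously for the elastic polymer: they compute the limiting free energy, obtain statistics of the Gibbs measure by differentiating it, and find one-step RSB at low temperature when the disorder is short-ranged. In their work $N$ tends to infinity before the size $L$ of the system does. That order of limits cannot decide whether a phase transition exists at finite $N$, since it produces RSB even for a single site.

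Here we apply the same idea to a spin glass on $\Z^d$, and show that for $d\ge3$ the conclusion survives when $L\to\infty$ with $N$ fixed. The model has $q=e^N$ states per site. The large $N$ limit of its free energy determines the mean overlap, which at low temperature is close to $1-\beta_K/\beta$ for an explicit $\beta_K$. We then prove a Peierls estimate for the interfaces between the region where two samples agree and the region where they disagree. It forces the overlap to be close to $0$ or to $1$, and so the overlap must be random.

The difficulty is that mean-field theory gives the free energy only up to an error proportional to the volume, while a Peierls argument needs it to the order of the surface. We get around this by using inequalities in which the unknown bulk terms cancel exactly. What is left is a surface tension, which the large $N$ limit shows to be large, and a centered random field, which is harmless when $d\geq 3$.

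\subsection{Model}

Fix $d\ge 3$ and an integer $q\ge2$, and write $[q]=\{1,\dots,q\}$. Let $\Lambda=(\Z/L\Z)^d$ be the torus, and let $E$ be its set of nearest-neighbor edges, so that $|E|=d|\Lambda|$. The side length $L$ is always a power of two. Each edge $xy$ carries an array $(V_{xy}(a,a'))_{a,a'\in[q]}$, with the convention $V_{yx}(a',a)=V_{xy}(a,a')$. All $q^2|E|$ entries are independent standard Gaussian variables. For $\sigma\in[q]^\Lambda$ and an inverse temperature $\beta>0$, we set
\[
H(\sigma)=\sum_{xy\in E}V_{xy}(\sigma_x,\sigma_y),\qquad Z=\sum_{\sigma}e^{\beta H(\sigma)},\qquad G(\sigma)=\frac{e^{\beta H(\sigma)}}{Z},\qquad F=\log Z.
\]
This is the finite-dimensional version of Derrida's random energy model \cite{Derrida} studied in \cite{FPR,AB}. We write $\P$ and $\E$ for the joint law of $V$ and of a sequence $\sigma^1,\sigma^2,\dots$ of conditionally independent samples from $G$. The overlap of two samples is
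\[
R_{ll'}=\frac{1}{|\Lambda|}\,\#\{x\in\Lambda:\sigma^l_x=\sigma^{l'}_x\}.
\]

\begin{defin}[The Mean-Field Parameters]
We let
\[
N=\log q,\qquad \beta_K=\sqrt{2N/d},\qquad m=\min(1,\beta_K/\beta).
\]
\end{defin}

\begin{remark}
When $q=2^M$, we may regard $\sigma_x$ as a block of $M$ Ising spins. Expanding $V_{xy}$ in the Walsh basis then presents $H$ as an Ising spin glass with finite-range multi-spin interactions and i.i.d.\ centered Gaussian couplings. For $q=2$ it is the Edwards--Anderson model in a random field. The Hamiltonian has no spin symmetry that could be broken, and no configuration is planted in the disorder.
\end{remark}

\subsection{Results on the Overlap Distribution}

In the three theorems below we fix $d\ge3$ and $\epsilon\in(0,1/10)$, and we assume that $q\ge q_0(d,\epsilon)$. The threshold $q_0$ depends on neither $\beta$ nor $L$. Our first result describes the overlap of two samples at every temperature.

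\begin{theorem}[Replica Symmetry Breaking]\label{thm:overlap}
For every $\beta>0$,
\begin{equation}\label{eq:main}
\lim_{L\to\infty}\P(\epsilon<R_{12}<1-\epsilon)=0,\qquad \limsup_{L\to\infty}\big|\P(R_{12}\le\epsilon)-m\big|\le\epsilon m.
\end{equation}
If $\beta\le(1-\epsilon)\beta_K$, then $\P(R_{12}\le\epsilon)\to1$. If $\beta\ge(1+\epsilon)\beta_K$, then
\[
\liminf_{L\to\infty}\P(R_{12}\le\epsilon)>0\qquad\text{and}\qquad\liminf_{L\to\infty}\P(R_{12}\ge1-\epsilon)>0.
\]
\end{theorem}

The top of the support of the limiting overlap therefore moves from $[0,\epsilon]$ to $[1-\epsilon,1]$ near $\beta_K$, without taking any value in between. In this sense the transition is discontinuous.

The next result concerns any number of samples. Write $l\sim l'$ if $R_{ll'}>1/2$, and let $\Pi_n$ be the partition of $\{1,\dots,n\}$ generated by this relation.

\begin{theorem}[One-Step Statistics]\label{thm:PD}
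For every $\beta>0$, every partition $\Pi$ of $\{1,\dots,n\}$, every block $B$ of $\Pi$ and every $l\in B$,
\[
\limsup_{L\to\infty}\Big|\P(\Pi_n=\Pi,\ n+1\sim l)-\frac{|B|-m}{n}\,\P(\Pi_n=\Pi)\Big|\le\epsilon.
\]
\end{theorem}

Without the error term, this is the rule for sampling from Poisson--Dirichlet weights with parameter $m$ \cite{Pitman}, which are the weights of the states in the one-step Parisi ansatz.

\subsection{Results on the Gibbs States}

We now place the same i.i.d.\ disorder on the edges of $\Z^d$. Let $\cG_\beta(V)$ be the set of infinite-volume Gibbs measures, in the sense of Dobrushin, Lanford and Ruelle. Its extreme points are called pure states.

\begin{theorem}[The Phase Transition]\label{thm:states}
Each of the following holds almost surely.
\begin{enumerate}
\item If $\beta$ is sufficiently small, depending on $d$ and $q$, there is exactly one pure state.
\item If $\beta\ge(1+\epsilon)\beta_K$, there is more than one pure state.
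\item If $(1+\epsilon)\beta_K\le\beta\le\beta_K/\epsilon$, there are infinitely many pure states.
\end{enumerate}
\end{theorem}

Our value of $q_0$ is very large, and the argument says nothing about the Ising Edwards--Anderson model. It also leaves a finer question about the present model.

\begin{problem}
For fixed large $q$, show that there is a single critical temperature, and that below it the limiting overlap distribution has exactly two atoms.
\end{problem}

\subsection{History and Related Works}

To our knowledge, RSB at positive temperature has not previously been proved for a short-range spin glass on $\Z^d$, in any dimension. Newman and Stein have found many constraints on the form it could take \cite{NS}. Franz and Toninelli \cite{FT} recovered the mean-field free energy in the limit of infinite interaction range. Chatterjee \cite{Chatterjee} established several signatures of glassiness in the Edwards--Anderson model at zero temperature. Recently, Pei proved the percolation of two-replica ``blue'' clusters on $\Z^d$ in sufficiently high dimension \cite{Pei1}, which is a step towards a transition, and proved spin-glass order on the hierarchical Migdal--Kadanoff lattice \cite{Pei2}. Parisi hierarchies in short-range vector models are studied in \cite{VKL}.

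Predictions for models like ours have conflicted. A replica renormalization scheme finds a transition \cite{CBTT}, and there is numerical evidence for one-step RSB in a three-dimensional Potts glass \cite{TH}. Arguments against one-step RSB in finite dimension are discussed in \cite{YM}. For a class that includes the present model, the Migdal--Kadanoff analysis of Angelini and Biroli \cite{AB} gives a lower critical dimension above three, which they extrapolate to about $4.18$ as $q\to\infty$. Our results show that for large $q$ the transition is already present in dimension three.

Several ideas in the proof come from earlier work. The use of the large $N$ free energy to find the statistics of a lattice system follows \cite{MP,BK}. A surface tension between amorphous states is postulated in \cite{KTW,BB}, and the analogy between the local overlap and the random field Ising model appears in \cite{SWHW,BCTT}. We control the random field by the coarse-graining of Chalker \cite{Chalker} and of Fisher, Fr\"ohlich and Spencer \cite{FFS}. Ding and Zhuang \cite{DZ} showed that this method applies to non-additive free energy differences, and can then be combined with a Peierls argument. We also use Shearer's entropy argument \cite{CGFS} and the Ghirlanda--Guerra identities \cite{GG,CG}. We do not claim the log-concavity in Lemma \ref{lem:conc} as new; see \cite{BM} for a related use of it in a mean-field model. The main new step is Proposition \ref{prop:tension}, which turns the random field analogy into an inequality.

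\subsection{Organization}

In Section \ref{sec:mf} we take the large $N$ limit and collect some tools. In Section \ref{sec:tension} we bound the weight of one interface, and in Section \ref{sec:contours} we bound all interfaces at once. Theorems \ref{thm:overlap} and \ref{thm:PD} are proved in Section \ref{sec:overlap}, and Theorem \ref{thm:states} in Section \ref{sec:states}. Two multiscale estimates are deferred to Appendix \ref{sec:appendix}.

Throughout, $c$ and $C$ are positive constants depending only on $d$. We assume that $q$ is large and that $L\ge q$. The notation $o(\cdot)$ refers to $q\to\infty$, uniformly in $\beta$ and $L$.

\section{The Mean-Field Limit}\label{sec:mf}

In this section we compute the energy in the limit of large $N$, and state a result that divides the entropy among the sites. We write $\sigma=\sigma^1$ and $\sigma'=\sigma^2$. For a set $B$ of edges, $V_B$ is the disorder on $B$ and $H_B$ is the part of $H$ coming from $B$. Shannon entropy and mutual information under $\P$ are denoted by $\Ent$ and $\I$. Set
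\[
p=\frac{\E F}{|\Lambda|},\qquad u=\frac{\E H(\sigma)}{|E|},\qquad s=\frac{\Ent(\sigma\mid V)}{|\Lambda|},\qquad\text{so that}\qquad p=d\beta u+s.
\]
The torus is edge-transitive, so $\E H_B(\sigma)=u|B|$. Let $\Delta_{ll'}$ be the fraction of edges having an endpoint at which $\sigma^l$ and $\sigma^{l'}$ differ. Then
\begin{equation}\label{eq:Delta}
1-R_{ll'}\le\Delta_{ll'}\le2(1-R_{ll'}),
\end{equation}
and the covariance of $H$ at two fixed configurations is $|E|(1-\Delta)$.

A gauge transformation permutes the labels $[q]$ separately at each site, and acts on $V$ and $\sigma$ together. It preserves their joint law. Hence $\sigma$ is uniformly distributed, and
\begin{equation}\label{eq:info}
\I(\sigma;V)=(N-s)|\Lambda|.
\end{equation}

We recall a standard fact \cite{BL,Ledoux}. If a probability density on Euclidean space has the form $e^{-U}$ with $\nabla^2U\ge\mathrm{Id}$, then a $K$-Lipschitz function has variance at most $K^2$, and exceeds its mean by $t$ with probability at most $e^{-t^2/2K^2}$.

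\begin{lem}\label{lem:conc}
Let $\phi(V,\sigma)$ be gauge invariant, and $K$-Lipschitz in $V$ for each $\sigma$. Then $\Var\,\phi\le K^2$ and $\P(|\phi-\E\phi|\ge t)\le2e^{-t^2/2K^2}$.
\end{lem}
\begin{proof}
Given $\sigma$, the density of $V$ is proportional to
\begin{equation}\label{eq:density}
\exp\big(-|V|^2/2+\beta H(\sigma)-F\big).
\end{equation}
Here $H(\sigma)$ is linear in $V$ and $F$ is convex in $V$, so the fact above applies conditionally on $\sigma$. By gauge invariance, $\E[\phi\mid\sigma]$ does not depend on $\sigma$.
\end{proof}

A first consequence is that the Ghirlanda--Guerra identities for $\Delta$ hold at every temperature.

\begin{lem}\label{lem:GG}
We have $\E\Delta_{12}=u/\beta$. If $f$ is a function of $\sigma^1,\dots,\sigma^n$ with $|f|\le1$, then
\[
\Big|\E\Big[f\Big(n\Delta_{1,n+1}-\sum_{l=2}^n\Delta_{1l}\Big)\Big]-\frac u\beta\,\E f\Big|\le\frac{1}{\beta\sqrt{|E|}}.
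\]
\end{lem}
\begin{proof}
Gaussian integration by parts gives
\[
\E[fH(\sigma^1)]=\beta|E|\,\E\Big[f\Big(\sum_{l=1}^n(1-\Delta_{1l})-n(1-\Delta_{1,n+1})\Big)\Big].
\]
The case $n=1$, $f=1$ is the first claim. The second follows because $\Var\,H(\sigma^1)\le|E|$ by Lemma \ref{lem:conc}.
\end{proof}

We now take the large $N$ limit. For this model it is elementary.

\begin{prop}\label{prop:mf}
For all $\beta>0$,
\[
\frac{du^2}{2}\le N-s\qquad\text{and}\qquad \min(\beta,\beta_K)-o(\beta_K)\le u\le\min(\beta,\beta_K).
\]
For $\beta\le\beta_K$ we also have $p\ge N+d\beta^2/2-o(N)$.
\end{prop}
\begin{proof}
A law with mean vector $w$ has relative entropy at least $|w|^2/2$ with respect to the standard Gaussian. Given $\sigma$, each of the $|E|$ entries used by $\sigma$ has mean $u$. Thus $\I(\sigma;V)\ge|E|u^2/2$, and \eqref{eq:info} gives the first claim. Since $s\ge0$, we get $u\le\beta_K$. Lemma \ref{lem:GG} gives $0\le u\le\beta$.

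For the lower bound, visit the sites in lexicographic order, and choose each spin to maximize the energy of the edges joining it to earlier sites. All but a fraction $C/L$ of the sites have $d$ such edges. At these sites we take the maximum of $q$ fresh independent centered Gaussians of variance $d$, and the other sites contribute a non-negative mean. Therefore $\E\max H\ge(1-o(1))\sqrt{2dN}\,|\Lambda|$, and $p(\beta_K)\ge2N-o(N)$.

The function $p$ is convex in $\beta$, with $p(0)=N$ and $p'(\beta)=d\cdot u(\beta)$. For $\beta\le\beta_K$ it follows that
\[
N+\frac{d\beta^2}{2}-p(\beta)=d\int_0^\beta(t-u(t))\,\mathrm{d}t\le d\int_0^{\beta_K}(t-u(t))\,\mathrm{d}t=2N-p(\beta_K)\le o(N).
\]
This is the last claim. Since $u$ is non-decreasing, the first integral is at least $(\beta-u(\beta))^2/2$, so $\beta-u(\beta)=o(\beta_K)$. For $\beta>\beta_K$ we use $u(\beta)\ge u(\beta_K)$.
\end{proof}

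The energy $H(\sigma)$ is a sum of local terms, and Lemma \ref{lem:conc} controls its partial sums. We will need a similar decomposition of $-\log G(\sigma)$. Identify $\Lambda$ with $\{0,\dots,L-1\}^d$. For a power of two $r\le L$, an \emph{$r$-cube} is one of the cubes of side $r$ in the standard dyadic partition of $\Lambda$. Put $\alpha=1/(20d)$.

\begin{prop}\label{prop:J}
There are non-negative functions $(J_x)_{x\in\Lambda}$ of $(V,\sigma)$ such that the sums $J(X)=\sum_{x\in X}J_x$ have the following properties.
\begin{enumerate}
\item[(a)] $J(\Lambda)=-\log G(\sigma)$, and $\E J_x=s$ for every $x$.
\item[(b)] For every $X\subseteq\Lambda$, we have $\E\exp\big(-\log G(\sigma_X\mid\sigma_{X^c})-J(X)\big)\le1$.
\item[(c)] If $X$ is a non-empty union of $r$-cubes and $t>0$, then
\[
\P\Big(\big|J(X)-s|X|\big|>\frac{CN|X|}{r(Nr)^{\alpha}}+2t\Big)\le2\exp\Big(-\frac{ct^2}{\beta^2|X|(Nr)^{1/3}}\Big)+e^{-t}.
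\]
\end{enumerate}
\end{prop}

The proof is given in Appendix \ref{sec:appendix}.

\section{Results on the Surface Tension}\label{sec:tension}

In this section and the next we assume that $\beta\ge\beta_K/2$, and we set
\[
\tau=\frac{\beta\sqrt N}{1000d},\qquad\theta=\min\Big(1,\frac{8\sqrt N}{\beta}\Big).
\]
Note that $\tau\ge cN$ and $\tau/\beta\ge c\sqrt N$. Proposition \ref{prop:mf} gives $u\ge\beta_K/3$, and hence $N-s\ge N/9$. Consequently
\begin{equation}\label{eq:tension}
\frac{N-s}{2d\theta}-\beta\ge\frac{\beta\sqrt N}{144d}-\beta\ge6\tau.
\end{equation}

For $D\subseteq\Lambda$, let $E_D$ be the set of edges with both endpoints in $D$, and let $\partial D$ be the set of edges with exactly one. When we write $xy\in\partial D$, we mean that $x\in D$ and $y\notin D$.

\begin{defin}[Interfaces and the Random Field]
Given $\sigma$, let $\cE_D$ be the set of configurations $\sigma'$ such that $\sigma'_x\ne\sigma_x$ and $\sigma'_y=\sigma_y$ for every $xy\in\partial D$. With $B=E_D\cup\partial D$, let
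\[
\Xi(D)=\big(\E[F\mid V_{E_D}]-\E F\big)-\beta\big(H_B(\sigma)-u|B|\big)-\big(J(D)-s|D|\big).
\]
\end{defin}

Both $G(\cE_D)$ and $\Xi(D)$ are functions of $(V,\sigma)$. Since $F=\beta H(\sigma)+J(\Lambda)$, we have
\begin{equation}\label{eq:zero}
\Xi(\emptyset)=\Xi(\Lambda)=0.
\end{equation}
This identity will take the place of the spin-flip symmetry in the usual Peierls argument. The goal of this section is the following bound.

\begin{prop}\label{prop:tension}
For every $D\notin\{\emptyset,\Lambda\}$,
\[
\P\big(\log G(\cE_D)>\Xi(D)-4\tau|\partial D|\big)\le2e^{-cN|\partial D|}.
\]
\end{prop}

The proof has three steps. First, the disorder outside $D$ leaves an entropy of order $N|\partial D|$ in the spins bordering $D$. Second, the full system converts this entropy into free energy, so it does better than it would with a fixed boundary condition on $D$. Third, a configuration in $\cE_D$ sees nothing better than a fixed boundary condition.

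Fix $D$. Let $O=E_{D^c}$, and let $\Gamma$ be the set of sites of $D^c$ that have a neighbor in $D$. For $\eta\in[q]^\Gamma$, let $Z^{\mathrm{out}}(\eta)$ be the sum of $e^{\beta H_O}$ over the configurations on $D^c$ that equal $\eta$ on $\Gamma$. By the Markov property,
\begin{equation}\label{eq:S}
\log Z^{\mathrm{out}}(\sigma_\Gamma)=\beta H_O(\sigma)+S,\qquad\text{where } S=-\log G(\sigma_{D^c\setminus\Gamma}\mid\sigma_{D\cup\Gamma}).
\end{equation}
Proposition \ref{prop:J}(b), the non-negativity of $J$ and Jensen's inequality give
\begin{equation}\label{eq:SJ}
\E e^{S-J(D^c)}\le1,\qquad\E S\le s|D^c|.
\end{equation}

\begin{lem}\label{lem:entropy}
We have
\[
\Ent(\sigma_\Gamma\mid V_O)\ge\big(s|D^c|-\E S\big)+\frac{N-s}{2d}|\partial D|.
\]
\end{lem}
\begin{proof}
Order the edges, and put $i_e=\I(\sigma;V_e\mid V_{\{e'<e\}})$. The arrays $V_e$ are independent. Hence for $e\notin B$ the quantity $\I(\sigma;V_e\mid V_B)=\I((\sigma,V_B);V_e)$ increases with $B$. The chain rule then gives $\I(\sigma;V_B)\le\sum_{e\in B}i_e$ for every $B$, with equality for $B=E$. We apply this to all images of $O$ under automorphisms of the torus and average. By edge-transitivity and \eqref{eq:info},
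\[
\I(\sigma;V_O)\le\frac{|O|}{|E|}\I(\sigma;V)=\frac{N-s}{d}|O|.
\]
Since $\sigma$ is uniform and $|O|=d|D^c|-|\partial D|/2$, we obtain
\[
\Ent(\sigma_{D^c}\mid V_O)\ge N|D^c|-\I(\sigma;V_O)\ge s|D^c|+\frac{N-s}{2d}|\partial D|.
\]
The conditional law of $\sigma_{D^c\setminus\Gamma}$ given $(\sigma_{D\cup\Gamma},V)$ depends only on $(\sigma_\Gamma,V_O)$. So the left-hand side equals $\Ent(\sigma_\Gamma\mid V_O)+\E S$.
\end{proof}

The second step rests on an inequality for a single edge. It is a lower bound of one-step RSB form, with $\theta$ in the role of the Parisi parameter. For a positive vector $w$, write $\|w\|_\kappa=(\sum_iw_i^\kappa)^{1/\kappa}$.

\begin{lem}\label{lem:edge}
Let $\Omega$ be a finite set, let $\omega\mapsto a_\omega$ map $\Omega$ onto $[q]$, and let $w:\Omega\times[q]\to(0,\infty)$. Let $v(a,i)$ and $g(a)$, for $a,i\in[q]$, be independent standard Gaussians. For $\kappa\in\{1,\theta\}$,
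\[
\E\log\sum_{\omega,i}w(\omega,i)e^{\beta v(a_\omega,i)}\ge\E\log\sum_\omega\|w(\omega,\cdot)\|_\kappa\,e^{\beta g(a_\omega)}-\beta.
\]
\end{lem}
\begin{proof}
For $\kappa\le1$, the function $\|\cdot\|_\kappa$ is superadditive on positive vectors. Grouping the $\omega$ by the value of $a_\omega$, we may thus assume that $\Omega=[q]$ and $a_\omega=\omega$. Put $\pi_a(i)=w(a,i)^\kappa/\|w(a,\cdot)\|_\kappa^\kappa$, which is a probability vector.

If $\kappa=1$, sample $i_a$ from $\pi_a$, independently of $v$. The sum on the left is the average over $(i_a)$ of $\sum_a\|w(a,\cdot)\|_1e^{\beta v(a,i_a)}$, and the claim follows from Jensen's inequality.

Otherwise $\beta\kappa=8\sqrt N$, and we couple the two sides. Let $\Phi$ be the Gaussian distribution function and let $\lambda=-\log\Phi$. The variables $\lambda(v(a,i))$ are independent standard exponentials, so $\min_i\lambda(v(a,i))/\pi_a(i)$ is also a standard exponential. Let $i_a$ attain this minimum, and define $g(a)$ by
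\[
\lambda(g(a))=\lambda(v(a,i_a))/\pi_a(i_a).
\]
Then the $g(a)$ are independent standard Gaussians, and $g(a)\le v(a,i_a)$. By the usual bound on the Mills ratio,
\[
|(\log\lambda)'(t)|\le\frac{\Phi'(t)}{\Phi(t)(1-\Phi(t))}\le2(|t|+1).
\]
Let $v_*$ be the largest of all the $|v(a,i)|$ and $|g(a)|$. If $v_*\le3\sqrt N$, the last two displays give $\log(1/\pi_a(i_a))\le\beta\kappa\,(v(a,i_a)-g(a))$. Equivalently,
\[
w(a,i_a)e^{\beta v(a,i_a)}\ge\|w(a,\cdot)\|_\kappa\,e^{\beta g(a)}\qquad\text{for all }a.
\]
On this event the logarithm on the left of the claim is therefore at least the one on the right. If $v_*>3\sqrt N$, we use $\|w\|_\kappa\le q^{1/\kappa}\|w\|_1$ to see that it falls short by at most $2\beta v_*+N/\kappa\le3\beta v_*$. Finally, $\E[v_*;v_*>3\sqrt N]\le Cq^2e^{-9N/2}\le1/3$.
\end{proof}

Let $g_{xy}(a)$, for $xy\in\partial D$ and $a\in[q]$, be new independent standard Gaussians, and set
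\[
Z^{\mathrm{in}}(g)=\sum_{\xi\in[q]^D}\exp\Big(\beta H_{E_D}(\xi)+\beta\sum_{xy\in\partial D}g_{xy}(\xi_x)\Big),\qquad f_D=\E_g\log Z^{\mathrm{in}}(g).
\]
The quantity $f_D$ is a function of $V_{E_D}$. It is the free energy in $D$ under a fixed boundary condition, averaged over the boundary edges.

\begin{lem}\label{lem:fixed}
For every value of $V_{E_D}$,
\[
f_D\le\E[F\mid V_{E_D}]-\beta u|O|-s|D^c|-6\tau|\partial D|.
\]
\end{lem}
\begin{proof}
Fix $V_{E_D}$ and $V_O$, and write
\[
Z=\sum_{\xi\in[q]^D}\sum_{\eta\in[q]^\Gamma}e^{\beta H_{E_D}(\xi)}Z^{\mathrm{out}}(\eta)\exp\Big(\beta\sum_{xy\in\partial D}V_{xy}(\xi_x,\eta_y)\Big).
\]
Number the sites of $\Gamma$ as $1,\dots,n$, and define
\[
Y_j(\eta_1,\dots,\eta_j)=\Big(\sum_{\eta_{j+1},\dots,\eta_n}Z^{\mathrm{out}}(\eta)^\theta\Big)^{1/\theta}.
\]
Thus $Y_n=Z^{\mathrm{out}}$, and $Y_{j-1}$ is obtained from $Y_j$ by taking $\|\cdot\|_\theta$ in the last variable.

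For $j=n,\dots,1$ in turn, we apply Lemma \ref{lem:edge} to each boundary edge $xj$, conditionally on the variables of the other edges. We take $\omega=(\xi,\eta_1,\dots,\eta_{j-1})$, $a_\omega=\xi_x$ and $i=\eta_j$. For all but the last boundary edge at $j$ we use $\kappa=1$, which just replaces $V_{xj}(\xi_x,\eta_j)$ by $g_{xj}(\xi_x)$. At the last edge, the weight $w(\omega,\eta_j)$ depends on $\eta_j$ only through the factor $Y_j$. There we use $\kappa=\theta$, which also removes the sum over $\eta_j$ and replaces $Y_j$ by $Y_{j-1}$. After $|\partial D|$ applications we have
\[
\E[F\mid V_{E_D},V_O]\ge f_D+\log Y_0-\beta|\partial D|.
\]

It remains to average over $V_O$. Apply the Gibbs variational inequality to the conditional law of $\sigma_\Gamma$ given $V_O$. This gives
\[
\E\log Y_0\ge\E\log Z^{\mathrm{out}}(\sigma_\Gamma)+\frac1\theta\Ent(\sigma_\Gamma\mid V_O)\ge\beta u|O|+s|D^c|+\frac{N-s}{2d\theta}|\partial D|.
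\]
In the second inequality we used \eqref{eq:S} and Lemma \ref{lem:entropy}, together with $\theta\le1$ and $s|D^c|-\E S\ge0$. We conclude by \eqref{eq:tension}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tension}]
We have $G(\cE_D)=Z^{\mathrm{out}}(\sigma_\Gamma)Z^{\ne}/Z$, where
\[
Z^{\ne}=\sum_\xi\exp\Big(\beta H_{E_D}(\xi)+\beta\sum_{xy\in\partial D}V_{xy}(\xi_x,\sigma_y)\Big),
\]
and the sum is over those $\xi\in[q]^D$ with $\xi_x\ne\sigma_x$ for all $xy\in\partial D$.

Condition on $\sigma$ and on all entries of $V$ except the $V_{xy}(a,\sigma_y)$ with $xy\in\partial D$ and $a\ne\sigma_x$. These remaining entries do not appear in $H(\sigma)$. By \eqref{eq:density}, their conditional density with respect to the standard Gaussian is proportional to $1/Z$, which decreases in each of them. On the other hand, $Z^{\ne}$ increases in each of them. By Harris's inequality for product measures, $Z^{\ne}$ becomes stochastically larger when they are replaced by independent standard Gaussians. So $Z^{\ne}$ is conditionally stochastically dominated by $Z^{\mathrm{in}}(g)$. As $\log Z^{\mathrm{in}}$ is $\beta|\partial D|^{1/2}$-Lipschitz in $g$,
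\[
\P\big(\log Z^{\ne}>f_D+\tau|\partial D|\big)\le e^{-\tau^2|\partial D|/2\beta^2}\le e^{-cN|\partial D|}.
\]
By \eqref{eq:SJ}, we also have $\P(S>J(D^c)+\tau|\partial D|)\le e^{-\tau|\partial D|}\le e^{-cN|\partial D|}$. Outside these two events, \eqref{eq:S} and Lemma \ref{lem:fixed} give
\[
\log G(\cE_D)\le\beta\big(H_O(\sigma)-u|O|\big)+\big(J(D^c)-s|D^c|\big)+\E[F\mid V_{E_D}]-F-4\tau|\partial D|.
\]
Since $F-\E F=\beta(H(\sigma)-u|E|)+(J(\Lambda)-s|\Lambda|)$, the right-hand side is $\Xi(D)-4\tau|\partial D|$.
\end{proof}

\section{Results on Contours}\label{sec:contours}

We now show that $\Xi(D)$ is unlikely to overcome the surface tension for any contour around a given site. We first bound the increments of $\Xi$, and then sum them over a sequence of coarse-grainings, as in \cite{Chalker,FFS,DZ}.

\begin{lem}\label{lem:increment}
Let $b>0$, and let $D$ and $D'$ be unions of $r$-cubes with $|D\triangle D'|\le rb$. Then
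\[
\P\big(|\Xi(D)-\Xi(D')|>C\tau b(Nr)^{-\alpha}\big)\le C\exp\big(-cN^{3/5}br^{-7/5}\big).
\]
\end{lem}
\begin{proof}
Let $t=\tau b(Nr)^{-\alpha}$. At most $2drb$ edges meet $D\triangle D'$. Conditionally on $V_{E_D\cap E_{D'}}$, the variable $\E[F\mid V_{E_D}]-\E[F\mid V_{E_D\cap E_{D'}}]$ is a centered, $\beta\sqrt{2drb}$-Lipschitz function of independent Gaussians. The same is true with $D$ and $D'$ exchanged. The increment of the energy term of $\Xi$ is centered, gauge invariant and $\beta\sqrt{2drb}$-Lipschitz, so Lemma \ref{lem:conc} applies to it. For the last term of $\Xi$ we apply Proposition \ref{prop:J}(c) to $D\setminus D'$ and to $D'\setminus D$. The first term in that deviation bound is at most $Ct$, because $N\le C\tau$. Altogether,
\[
\P\big(|\Xi(D)-\Xi(D')|>Ct\big)\le C\exp\Big(-\frac{ct^2}{\beta^2rb(Nr)^{1/3}}\Big)+2e^{-t}.
\]
We have $\tau^2/\beta^2\ge cN$, $\tau\ge cN$ and $1/3+2\alpha\le2/5$. So both exponents are at least $cN^{3/5}br^{-7/5}$ in absolute value.
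\end{proof}

Let $\cC(x,b)$ be the family of sets $A\ni x$ such that $A$ and $A^c$ are connected, $|A|\le|\Lambda|/2$ and $|\partial A|=b$. Let $A_r$ be the union of the $r$-cubes in which $A$ occupies more than half of the sites. The following is a version for the torus of the estimates in \cite{FFS}. We prove it in Appendix \ref{sec:appendix}.

\begin{lem}\label{lem:geometry}
There is a constant $C_0\ge1$, and for each $b\ge 1$ a power of two $r_b\le\min(L,Cb^{1/(d-1)})$, such that the following hold.
\begin{enumerate}
\item[(a)] Every $A\in\cC(x,b)$ has $|A|\le C_0b^{d/(d-1)}$ and $A_{r_b}=\emptyset$.
\item[(b)] Every $A\in\cC(x,b)$ has $|A_r\triangle A_{2r}|\le Crb$ for $r<r_b$.
\item[(c)] For $r\le r_b$, there are at most $\exp(Cbr^{1-d}\log(2r))$ sets $A_r$ with $A\in\cC(x,b)$.
\end{enumerate}
\end{lem}

Call the sites $x_1,\dots,x_k$ \emph{$b$-separated} if their mutual distances exceed $3C_0b^2$. By (a), any sets $A^i\in\cC(x_i,b)$ are then disjoint and non-adjacent.

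\begin{prop}\label{prop:peierls}
Let $k,b\ge1$, and let $x_1,\dots,x_k$ be $b$-separated. Let $\cD$ consist of the sets $A^1\cup\dots\cup A^k$ with $A^i\in\cC(x_i,b)$, together with their complements. Then
\[
\P\Big(\sum_{D\in\cD}G(\cE_D)>e^{-2\tau kb}\Big)\le\exp\big(-\sqrt N\,kb^{1/4}\big).
\]
\end{prop}
\begin{proof}
For $D=\bigcup_iA^i$ put $D_r=\bigcup_iA^i_r$, and for the complement of such a set take the complement of $D_r$. Then $D_1=D$ and $D_{r_b}\in\{\emptyset,\Lambda\}$. By \eqref{eq:zero},
\[
\Xi(D)=\sum_{r<r_b}\big(\Xi(D_r)-\Xi(D_{2r})\big),
\]
where $r$ runs over powers of two. We have $|D_r\triangle D_{2r}|\le Crkb$.

We now use $d\ge3$. It gives $r^{1-d}\log(2r)\le Cr^{-7/5}$, and also $br^{-7/5}\ge cb^{3/10}$ for $r\le r_b$. By Lemma \ref{lem:geometry}(c), there are therefore at most $\exp(Ckbr^{-7/5})$ pairs $(D_r,D_{2r})$. We apply Lemma \ref{lem:increment} to all of them, for all $r<r_b$. Since $N$ is large, the probability that one of these bounds fails is at most
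\[
\sum_{r<r_b}C\exp\big(-cN^{3/5}kbr^{-7/5}\big)\le C\log(2b)\exp\big(-cN^{3/5}kb^{3/10}\big)\le\tfrac12\exp\big(-\sqrt N\,kb^{1/4}\big).
\]
If none fails, then $|\Xi(D)|\le C\tau kbN^{-\alpha}\le\tau kb$ for all $D\in\cD$.

Each $D\in\cD$ has $|\partial D|=kb$, and $|\cD|\le e^{Ckb}$ by the case $r=1$ of Lemma \ref{lem:geometry}(c). By Proposition \ref{prop:tension}, outside a further event of probability at most $2e^{(C-cN)kb}$, we have $G(\cE_D)\le e^{-3\tau kb}$ for all $D\in\cD$. Summing over $\cD$ completes the proof.
\end{proof}

We record the two consequences that we need. Put
\[
\delta=10\sum_{b\ge1}\exp\big(-\sqrt N\,b^{1/4}\big)=o(1).
\]
For $W\subseteq\Lambda$, let $R^W_{ll'}$ be the fraction of the sites of $W$ at which $\sigma^l$ and $\sigma^{l'}$ agree.

\begin{corr}\label{corr:order}
\begin{enumerate}
\item[(a)] For any sites $x$ and $y$, with probability at least $1-\delta$,
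\[
G(\sigma':\sigma'_x\ne\sigma_x,\ \sigma'_y=\sigma_y)\le e^{-\tau}.
\]
\item[(b)] Fix $q$. With probability tending to one as $|W|\to\infty$, uniformly in $L$ and $W$, the overlaps $R_{12}$ and $R^W_{12}$ either both lie in $[0,\delta]$ or both lie in $[1-\delta,1]$.
\end{enumerate}
\end{corr}
\begin{proof}
Let $\cN_b^+$ be the set of sites $x$ such that $\sigma'\in\cE_A$ for some $A\in\cC(x,b)$. Define $\cN_b^-$ in the same way with $\cE_{A^c}$, and let $\cN$ be the union of all these sets.

We claim that if $\sigma'_x\ne\sigma_x$ and $\sigma'_y=\sigma_y$, then $x\in\cN$ or $y\in\cN$. Let $K$ be the component of $x$ in the set where $\sigma'$ and $\sigma$ differ. Define $D$ by letting $D^c$ be the component of $y$ in $K^c$. Then $D$ and $D^c$ are connected, and every edge of $\partial D$ joins $K$ to $K^c$. Hence $\sigma'\in\cE_D$. One of $D$ and $D^c$ has at most $|\Lambda|/2$ sites, which proves the claim. Part (a) follows by summing Proposition \ref{prop:peierls} over $b$, with $k=1$, at both $x$ and $y$.

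The claim shows that $\sigma$ and $\sigma'$ either agree everywhere outside $\cN$ or disagree everywhere outside $\cN$. For (b), it is thus enough to show that $\P(|\cN\cap W|>\delta|W|)\to0$ as $|W|\to\infty$, and to apply this to both $W$ and $\Lambda$. Let $\rho_b^\pm=|\cN_b^\pm\cap W|/|W|$ and $\pi_b=2\exp(-\sqrt N\,b^{1/4})$. If $b$-separated sites $x_1,\dots,x_k$ all lie in $\cN_b^+$, or all lie in $\cN_b^-$, then $\sigma'\in\cE_D$ for some $D\in\cD$. By Proposition \ref{prop:peierls}, this has probability at most $\pi_b^k$. The proportion of $k$-tuples in $W$ that are not $b$-separated is at most $Ck^2b^{2d}/|W|$. Therefore
\[
\limsup_{|W|\to\infty}\E(\rho_b^\pm)^k\le\pi_b^k\qquad\text{for every }k,
\]
and so $\P(\rho_b^\pm>2\pi_b)\to0$ for each $b$. The thresholds $2\pi_b$, summed over $b$ and both signs, add up to $4\delta/5$. Finally, $\E\rho_b^\pm\le\pi_b$. By Markov's inequality, the probability that the terms with $b>b_0$ contribute more than $\delta/5$ tends to zero as $b_0\to\infty$, uniformly in $W$ and $L$.
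\end{proof}

\section{Results on the Overlap}\label{sec:overlap}

In this section we prove Theorems \ref{thm:overlap} and \ref{thm:PD}. Corollary \ref{corr:order}(b) and the identity $\E\Delta_{12}=u/\beta$ already determine $\P(R_{12}\le\epsilon)$ up to an additive error $o(1)$. To reach arbitrarily low temperatures with $q$ fixed, we need the error to be small compared with $m$. This is the purpose of the next lemma.

\begin{lem}\label{lem:twopoint}
For $\beta\ge\beta_K/2$ and any sites $x$ and $y$, we have $\P(\sigma'_x\ne\sigma_x,\ \sigma'_y=\sigma_y)=o(m)$. In particular, $\E[R_{12}(1-R_{12})]=o(m)$.
\end{lem}
\begin{proof}
Choose a neighbor $z$ of $x$, and let $v=V_{xz}(\sigma_x,\sigma_z)$. Let $\gamma$ be the Gibbs probability in Corollary \ref{corr:order}(a), so that our aim is to bound $\E\gamma$. Let $\pi\ge\gamma$ be the Gibbs probability that $(\sigma'_x,\sigma'_z)\ne(\sigma_x,\sigma_z)$.

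Condition on $\sigma$ and on all entries of $V$ other than $v$. The ratio $\rho=\gamma/\pi\in[0,1]$ does not depend on $v$, and $\partial_v\log\pi=-\beta(1-\pi)$. By \eqref{eq:density}, the conditional density of $v$ has logarithmic derivative $-v+\beta\pi$. Hence, for $h$ bounded and Lipschitz in $v$,
\begin{equation}\label{eq:ibp}
\E[vh]=\E[\partial_vh]+\beta\,\E[\pi h].
\end{equation}
Taking $h=\rho$ gives $\beta\,\E\gamma=\E[\rho v]$. Next take
\[
h=\min\Big(1,\Big(\frac{\log(1/\pi)-\tau/2}{\beta}+1\Big)_+\Big).
\]
Then $\partial_vh\le1$, and $h>0$ implies $\pi\le e^{\beta-\tau/2}\le e^{-\beta}$. So \eqref{eq:ibp} gives $\E[vh]\le2$. The variable $v$ has mean $u\in[0,\beta_K]$ and variance at most one, by Lemma \ref{lem:conc}. It follows that $\E[v_+h]\le3$ and $\|v\|_2\le\beta_K+1$.

Since $h=1$ when $\pi\le e^{-\tau/2}$, we have $\rho\le\one_{\{\gamma>e^{-\tau}\}}+e^{-\tau/2}+h$. By Corollary \ref{corr:order}(a) and the Cauchy--Schwarz inequality,
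\[
\beta\,\E\gamma\le\E[\rho v_+]\le(\beta_K+1)\big(\sqrt\delta+e^{-\tau/2}\big)+3=o(\beta_K).
\]
As $\beta_K/\beta\le2m$, the first claim follows. The second is its average over $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:overlap}]
Write $R=R_{12}$, and suppose first that $\beta\ge\beta_K/2$. Corollary \ref{corr:order}(b) gives $\P(\delta<R<1-\delta)\to0$, which contains the first part of \eqref{eq:main}. By Lemma \ref{lem:GG} and Proposition \ref{prop:mf}, we have $\E\Delta_{12}=(1+o(1))m$. By \eqref{eq:Delta},
\[
(1-\delta)\P(R\le\delta)\le\E\Delta_{12}\le\P(R\le1/2)+4\,\E[R(1-R)].
\]
With Lemma \ref{lem:twopoint}, this shows that every limit point of $\P(R\le\epsilon)$ as $L\to\infty$ is $(1+o(1))m$. This proves the second part of \eqref{eq:main}. It also proves the claim for $\beta\ge(1+\epsilon)\beta_K$, where $0<m\le1/(1+\epsilon)$.

Next let $\beta_K/2\le\beta\le(1-\epsilon)\beta_K$. Proposition \ref{prop:mf} gives
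\[
s=p-d\beta u\ge N-d\beta^2/2-o(N)\ge\epsilon N/2.
\]
The variable $-\log G(\sigma')$ has mean $s|\Lambda|$ and, by Lemma \ref{lem:conc}, variance at most $4\beta^2|E|$. At most $(2q^\delta)^{|\Lambda|}$ configurations have overlap at least $1-\delta$ with $\sigma$. Therefore
\[
\P(R\ge1-\delta)\le\P\big(G(\sigma')>e^{-s|\Lambda|/2}\big)+\big(2q^\delta e^{-s/2}\big)^{|\Lambda|}\to0,
\]
and so $\P(R\le\epsilon)\to1$.

Finally let $\beta<\beta_K/2$. Here $m=1$, and it is enough to prove that $\P(R\ge\epsilon)\to0$. A given set of density $t$ is the agreement set of at most $q^{(2-t)|\Lambda|}$ pairs of configurations. For each such fixed pair $(\xi,\xi')$, we have $\E e^{\beta H(\xi)+\beta H(\xi')}\le e^{d\beta^2(1+t)|\Lambda|}$. Hence
\[
\P(R\ge\epsilon)\le\P\big(F<(p-1)|\Lambda|\big)+\max_{t\in[\epsilon,1]}\Big(2e^{2-2p}q^{2-t}e^{d\beta^2(1+t)}\Big)^{|\Lambda|}.
\]
The first term tends to zero, since $\Var\,F\le\beta^2|E|$. By Proposition \ref{prop:mf} and $d\beta^2\le N/2$, the quantity in the last parentheses is at most $e^{o(N)-\epsilon N/2}<1$.
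\end{proof}

We now fix $q$ and $\beta\ge\beta_K/2$, and pass to any subsequence of $L$ along which the array $(R_{ll'},\Delta_{ll'})_{l,l'\ge1}$ converges in law and $u/\beta$ converges to some $\mu$. We keep the same notation for the limiting array, which is exchangeable. By Proposition \ref{prop:mf}, $(1-o(1))m\le\mu\le m$.

Every limiting overlap lies in $[0,\delta]\cup[1-\delta,1]$, and $1-R$ satisfies the triangle inequality. So $\sim$ is an equivalence relation in the limit, and the probabilities of events defined by $\sim$ on finitely many indices converge. By \eqref{eq:Delta} and Lemma \ref{lem:GG}, the limit satisfies
\begin{equation}\label{eq:GG}
\big|\Delta_{ll'}-\one_{\{l\not\sim l'\}}\big|\le2\delta,\qquad n\,\E[f\Delta_{1,n+1}]-\sum_{l=2}^n\E[f\Delta_{1l}]=\mu\,\E f,
\end{equation}
for every function $f$ of $\Pi_n$.

\begin{proof}[Proof of Theorem \ref{thm:PD}]
If $\beta<\beta_K/2$, then $m=1$ and all blocks are singletons with probability tending to one, so the claim is clear. Otherwise, it is enough to consider a subsequential limit as above. By symmetry we may take $l=1$. Apply \eqref{eq:GG} with $f=\one_{\{\Pi_n=\Pi\}}$ and divide by $n$. Exactly $n-|B|$ indices lie outside $B$, so
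\[
\Big|\P(\Pi_n=\Pi,\ n+1\not\sim1)-\frac{n-|B|+\mu}{n}\,\P(\Pi_n=\Pi)\Big|\le4\delta.
\]
This gives the claim, with error at most $4\delta+|\mu-m|=o(1)$.
\end{proof}

\section{Results on the Gibbs States}\label{sec:states}

To prove Theorem \ref{thm:states}, we first count the classes of $\sim$ in a limiting array, and then show that distinct classes require distinct pure states. Let $\cP_k$ be the event that $\Pi_{2k}$ consists of the $k$ pairs $\{2i-1,2i\}$.

\begin{lem}\label{lem:classes}
If $\beta\ge(1+\epsilon)\beta_K$, then every limiting array has $\P(\cP_2)>0$. If also $\beta\le\beta_K/\epsilon$, then $\P(\cP_k)>0$ for all $k$.
\end{lem}
\begin{proof}
Let $f_n$ be the indicator that $1\not\sim l$ for all $2\le l\le n$. Put $\pi_n=\E f_n$, so that $\pi_1=1$, and put $a_n=\E[f_n\Delta_{12}]$. By exchangeability and the first part of \eqref{eq:GG},
\[
0\le\E[f_n\Delta_{1,n+1}]-a_{n+1}\le2\delta(\pi_n-\pi_{n+1}),\qquad(1-2\delta)\pi_{n+1}\le a_{n+1}\le\pi_{n+1}.
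\]
The second part of \eqref{eq:GG} then gives
\[
\mu\pi_n-2\delta n(\pi_n-\pi_{n+1})\le na_{n+1}-(n-1)a_n\le\mu\pi_n.
\]
We sum over $n\le K$ and use $\sum_{n\le K}n(\pi_n-\pi_{n+1})\le\sum_{n\le K}\pi_n$, to obtain
\begin{equation}\label{eq:sum}
(\mu-2\delta)\sum_{n\le K}\pi_n\le Ka_{K+1}\le\mu\sum_{n\le K}\pi_n.
\end{equation}

The upper bound shows that $\pi_\infty=\lim\pi_n$ satisfies $(1-2\delta)\pi_\infty\le\mu\pi_\infty$. Since $\mu\le1/(1+\epsilon)<1-2\delta$, we get $\pi_\infty=0$. Almost surely, then, no class of $\sim$ is a singleton. By exchangeability, $\P(\cP_k)>0$ as soon as there are at least $k$ classes with positive probability. For $k=2$ this holds by Theorem \ref{thm:overlap}.

If $\beta\le\beta_K/\epsilon$, then $\mu>2\delta$, and the lower bound in \eqref{eq:sum} gives $\pi_{K+1}\ge(\mu-2\delta)/K$. Now $\pi_n$ is also the probability that $n$ is the smallest element of its class. The expected number of classes is thus $\sum_n\pi_n=\infty$, so the number of classes is unbounded.
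\end{proof}

We use the following standard facts \cite{Georgii}. The set $\cG_\beta(V)$ is a non-empty compact simplex. It contains every limit of finite-volume Gibbs measures on increasing boxes, with arbitrary boundary conditions. Its extreme points are trivial on the tail $\sigma$-field. The maximum over $\cG_\beta(V)$ of the mean of a local function is a limit of maxima over boundary conditions, so $\cG_\beta(V)$ depends measurably on $V$.

\begin{proof}[Proof of Theorem \ref{thm:states}]
For (1), let $t_x$ be the largest total variation distance between two conditional laws of $\sigma_x$ given its neighbors. By the theorem of van den Berg and Maes \cite{vdBM}, the Gibbs measure is unique if independent site percolation with parameters $(t_x)$ almost surely has no infinite cluster. Averaged over $V$, this is a percolation process with finite range of dependence, and its density $\E t_0$ tends to zero as $\beta\to0$. Counting paths shows that it has no infinite cluster for small $\beta$.

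We turn to (2) and (3). The number of pure states, as an element of $\{1,2,\dots,\infty\}$, is one more than the dimension of $\cG_\beta(V)$. It is a translation-invariant function of $V$, and so it is almost surely constant. Suppose that it equals $k<\infty$. By Lemma \ref{lem:classes}, it suffices to show that $\P(\cP_{k+1})\to0$ as $L\to\infty$.

Define
\[
\chi(x,y)=\max_\nu\sum_{a,a'}\big|\nu(\sigma_x=a,\sigma_y=a')-\nu(\sigma_x=a)\nu(\sigma_y=a')\big|,
\]
where the maximum is over the $k$ pure states. Tail triviality gives $\chi(0,y)\to0$ as $y\to\infty$. By stationarity and bounded convergence, the quantity $\chi_W=2|W|^{-2}\sum_{x,y\in W}\chi(x,y)$ satisfies $\E\chi_W\to0$ as the box $W$ increases to $\Z^d$. Under the product of any two pure states, the overlap $R^W$ has variance at most $\chi_W$.

For $2k+2$ configurations, let $\cP^W$ be the event that
\[
R^W_{2i-1,2i}\ge3/4\quad\text{and}\quad R^W_{2j-1,2i}\le1/4\qquad\text{for all distinct }i,j\le k+1.
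\]
Consider a product $\nu_1\otimes\dots\otimes\nu_{2k+2}$ of pure states. There are $i\ne j$ with $\nu_{2i-1}=\nu_{2j-1}$, and for this pair the two overlaps above have the same mean. By Chebyshev's inequality, $\cP^W$ has probability at most $32\chi_W$. By linearity in each factor, the same bound holds for any product of Gibbs measures.

For a box $W'\supseteq W$, let $\psi(W,W')$ be the largest probability of $\cP^W$ under a product of $2k+2$ Gibbs measures on $W'$ with arbitrary boundary conditions. By compactness, $\limsup\psi(W,W')\le32\chi_W$ as $W'$ increases to $\Z^d$. On a sufficiently large torus, conditioning on the samples outside $W'$ gives $\P(\cP^W)\le\E\psi(W,W')$. By Fatou's lemma,
\[
\limsup_{L\to\infty}\P(\cP^W)\le32\,\E\chi_W.
\]
Finally, Corollary \ref{corr:order}(b) shows that $\P(\cP_{k+1}\setminus\cP^W)\to0$ as $|W|\to\infty$, uniformly in $L$. Letting $W$ increase to $\Z^d$ completes the proof.
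\end{proof}

\appendix

\section{Multiscale Estimates}\label{sec:appendix}

Here we prove Proposition \ref{prop:J} and Lemma \ref{lem:geometry}. For the first, we reveal the spins one at a time, starting with the walls of the coarsest dyadic grid. The information gained at a typical site then depends only on the nearby disorder.

\begin{proof}[Proof of Proposition \ref{prop:J}]
For a power of two $\ell\le L$, let $W_\ell$ be the set of sites having a coordinate divisible by $\ell$, and let $W_{2L}=\emptyset$. The sets $U_\ell=W_\ell\setminus W_{2\ell}$ partition $\Lambda$. Fix an order on $\Lambda$ in which every dyadic cube is an interval. List the sites by taking $U_L,U_{L/2},\dots,U_1$ in turn, using the fixed order within each. Let $J^0_x$ be minus the logarithm of the conditional probability under $G$ of $\sigma_x$, given the spins listed before $x$. Translating the whole construction by $z\in\Lambda$ defines $J^z_x$, $W^z_\ell$ and $U^z_\ell$. We set
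\[
J_x=\frac1{|\Lambda|}\sum_{z\in\Lambda}J^z_x.
\]

By the chain rule, $J^z(\Lambda)=-\log G(\sigma)$ for each $z$. Since $\E J^z_x=\E J^0_{x-z}$, part (a) follows.

For (b), fix $V$ and $\sigma_{X^c}$. The conditional mean of $e^{-J^z(X)}/G(\sigma_X\mid\sigma_{X^c})$ is $\sum_{\sigma_X}e^{-J^z(X)}$. This equals one, as we see by summing over the spins of $X$ from last to first. Jensen's inequality in $z$ gives (b).

For (c), let $M\ge2$ be the power of two with $(Nr)^{1/(12d)}\le M<2(Nr)^{1/(12d)}$. For $\ell\le\min(Mr,L)$, put $\ell'=\max(1,\ell/M)$. Let $X^z_\ell$ be the union of those translates by $z$ of $\ell'$-cubes that lie inside $X$, and let
\[
Y^z=X\setminus\bigcup_{\ell\le\min(Mr,L)}\big(X^z_\ell\cap U^z_\ell\big).
\]
We write $J(X)=\phi+T$, where $\phi$ is the average over $z$ of $J^z(X\setminus Y^z)$ and $T$ is the average over $z$ of $J^z(Y^z)$.

We first bound the Lipschitz constant of $\phi$. Fix $z$ and $\ell$, and call the components of $\Lambda\setminus W^z_{2\ell}$ cells. They have side at most $2\ell$, and no edge meets two of them. Given the spins on $W^z_{2\ell}$, different cells are independent under $G$. Let $P$ be a translated $\ell'$-cube that meets $U^z_\ell$. It meets a single cell $K$, and the sites of $P\cap U^z_\ell$ are consecutive in the list. Hence $J^z(P\cap U^z_\ell)$ is the difference of the logarithms of two partition functions on $K$, each with certain spins fixed to agree with $\sigma$. It depends on $V$ only through the edges meeting $K$, and it is $C\beta|K|^{1/2}$-Lipschitz.

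Each cell meets at most $(2M)^d$ of these cubes. Since $\ell\le Mr$, the cells meeting $X$ have total volume at most $CM^d|X|$. Different cells involve disjoint sets of variables, so $J^z(X^z_\ell\cap U^z_\ell)$ is $C\beta M^{3d/2}|X|^{1/2}$-Lipschitz. We sum over $\ell$ and average over $z$. The square of the Lipschitz constant of $\phi$ is then at most
\[
C\beta^2|X|M^{3d}\log^2(2Mr)\le C\beta^2|X|(Nr)^{1/3}.
\]
As $\phi$ is gauge invariant, Lemma \ref{lem:conc} bounds $\P(|\phi-\E\phi|>t)$ by the first term in (c).

It remains to treat $T$. A site $x\in X$ can lie in $Y^z$ for only two reasons. The first is that $2Mr\le L$ and $x\in W^z_{2Mr}$. The second is that, for some $\ell\in(M,Mr]$, it lies in $W^z_\ell$ and is within distance $\ell/M$ of the complement of its own $r$-cube. At most $C|X|\ell/(Mr)$ sites satisfy this distance condition, and a given site lies in $W^z_\ell$ for a fraction at most $d/\ell$ of the $z$. So the average $y$ of $|Y^z|$ over $z$ satisfies
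\[
y\le\frac{C|X|\log(2r)}{Mr}\le\frac{C|X|}{r(Nr)^\alpha}.
\]
Given $V$ and the earlier spins, the mean of $e^{J^z_x}$ is exactly $q$. Thus $\E e^{J^z(Y^z)}=e^{N|Y^z|}$, and Jensen's inequality gives $\E e^{T-Ny}\le1$. It follows that $0\le\E T\le Ny$, and that $0\le T\le Ny+t$ with probability at least $1-e^{-t}$. On that event $|T-\E T|\le Ny+t$, which proves (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geometry}]
We use the edge-isoperimetric inequality in the grid \cite{BoL}. It implies that any cube $P\subseteq\Lambda$, dyadic or not, contains at least $c\min(|P\cap A|,|P\setminus A|)^{(d-1)/d}$ edges of $\partial A$.

Taking $P=\Lambda$ gives $|A|\le C_0b^{d/(d-1)}$. Let $r_b$ be the least power of two with $r_b^d\ge2C_0b^{d/(d-1)}$, or $L$ if that is smaller. In both cases $A_{r_b}=\emptyset$, which proves (a).

A $2r$-cube on which $A_r$ and $A_{2r}$ differ contains at least $r^d/2$ sites from each of $A$ and $A^c$. It therefore contains at least $cr^{d-1}$ edges of $\partial A$. There are at most $Cbr^{1-d}$ such cubes, which proves (b).

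For (c), we first find a connected set $T\ni x$, with $|T|\le Cb$, that contains the endpoints of all edges of $\partial A$. Call two edges linked if they lie on a common plaquette, and let $B_1,\dots,B_j$ be the linked components of $\partial A$. Let $\omega_i$ be the function on oriented edges that equals the gradient of $\one_A$ on $B_i$ and vanishes elsewhere. It sums to zero around each plaquette. Its sum along a closed coordinate line thus depends only on the direction of the line.

If one of these sums is non-zero, then $B_i$ has an edge on every line in that direction, and $|B_i|\ge L^{d-1}$. If they all vanish, then $\omega_i$ is the gradient of a non-constant function. That function is constant on each of the connected sets $A$ and $A^c$, so $B_i=\partial A$. Hence either $j=1$ or $j\le bL^{1-d}$. Let $T$ consist of the sites of all plaquettes containing an edge of $\partial A$, of $j-1$ paths of length at most $dL$ joining the $B_i$, and of a shortest path from $x$ to $A^c$. The last path has length at most $C|A|^{1/d}\le Cb$, so $|T|\le Cb$.

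Now let $r<r_b$, the case $r=r_b$ being trivial. Up to complementation, $A_r$ is determined by the pairs of adjacent $r$-cubes of which exactly one lies in $A_r$. Each such pair lies in a cube of side $2r$, and as in (b) that cube contains at least $cr^{d-1}$ edges of $\partial A$. So there are at most $n=\lceil Cbr^{1-d}\rceil$ pairs. Since $r\le Cb^{1/(d-1)}$, the number $n$ is comparable to $br^{1-d}$.

For each pair, mark a site of $T$ in its cube of side $2r$. Given the marked site, there are at most $C$ possibilities for the pair. Some walk of length at most $2|T|$ starts at $x$ and visits all of $T$. We list the marks in the order in which this walk first visits them, and pad the list to length $n$ by repeating its last entry. The successive displacements, starting from $x$, form a vector in $\Z^{dn}$ of $\ell^1$-norm at most $Cb$. The number of possible sets $A_r$ is therefore at most
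\[
C^n\binom{\lfloor Cb\rfloor+dn}{dn}\le\big(C(1+b/n)\big)^{dn}\le\exp\big(Cbr^{1-d}\log(2r)\big).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~C. Angelini and G.~Biroli. Real space renormalization group theory of disordered models of glasses. \emph{Proc. Natl. Acad. Sci. USA} 114 (2017). arXiv:1604.03717.

\bibitem{BK} G.~Ben Arous and P.~Kivimae. Wandering exponents and the free energy of the high-dimensional elastic polymer. arXiv:2605.05631, 2026.

\bibitem{vdBM} J.~van den Berg and C.~Maes. Disagreement percolation in the study of Markov fields. \emph{Ann. Probab.} 22 (1994), 749--763.

\bibitem{BCTT} G.~Biroli, C.~Cammarota, G.~Tarjus and M.~Tarzia. Random-field-like criticality in glass-forming liquids. \emph{Phys. Rev. Lett.} 112 (2014), 175701.

\bibitem{BoL} B.~Bollob\'as and I.~Leader. Edge-isoperimetric inequalities in the grid. \emph{Combinatorica} 11 (1991), 299--314.

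\bibitem{BB} J.-P. Bouchaud and G.~Biroli. On the Adam--Gibbs--Kirkpatrick--Thirumalai--Wolynes scenario for the viscosity increase in glasses. \emph{J. Chem. Phys.} 121 (2004), 7347--7354.

\bibitem{BM} J.~Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350, 2026.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{CBTT} C.~Cammarota, G.~Biroli, M.~Tarzia and G.~Tarjus. Renormalization group analysis of the random first-order transition. \emph{Phys. Rev. Lett.} 106 (2011), 115705.

\bibitem{Chalker} J.~T. Chalker. On the lower critical dimensionality of the Ising model in a random field. \emph{J. Phys. C} 16 (1983), 6615--6622.

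\bibitem{Chatterjee} S.~Chatterjee. Spin glass phase at zero temperature in the Edwards--Anderson model. arXiv:2301.04112, 2023.

\bibitem{CGFS} F.~R.~K. Chung, R.~L. Graham, P.~Frankl and J.~B. Shearer. Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A} 43 (1986), 23--37.

\bibitem{CG} P.~Contucci and C.~Giardin\`a. \emph{Perspectives on Spin Glasses}. Cambridge University Press, 2012.

\bibitem{Derrida} B.~Derrida. Random-energy model: an exactly solvable model of disordered systems. \emph{Phys. Rev. B} 24 (1981), 2613--2626.

\bibitem{DZ} J.~Ding and Z.~Zhuang. Long range order for random field Ising and Potts models. \emph{Comm. Pure Appl. Math.} 77 (2024). arXiv:2110.04531.

\bibitem{EA} S.~F. Edwards and P.~W. Anderson. Theory of spin glasses. \emph{J. Phys. F} 5 (1975), 965--974.

\bibitem{FFS} D.~S. Fisher, J.~Fr\"ohlich and T.~Spencer. The Ising model in a random magnetic field. \emph{J. Stat. Phys.} 34 (1984), 863--870.

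\bibitem{FH} D.~S. Fisher and D.~A. Huse. Equilibrium behavior of the spin-glass ordered phase. \emph{Phys. Rev. B} 38 (1988), 386--411.

\bibitem{FPR} S.~Franz, G.~Parisi and F.~Ricci-Tersenghi. Mosaic length and finite interaction-range effects in a one-dimensional random energy model. \emph{J. Phys. A} 41 (2008), 324011.

\bibitem{FT} S.~Franz and F.~L. Toninelli. Kac limit for finite-range spin glasses. \emph{Phys. Rev. Lett.} 92 (2004), 030602.

\bibitem{Georgii} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. Second edition, de Gruyter, 2011.

\bibitem{GG} S.~Ghirlanda and F.~Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31 (1998), 9149--9155.

\bibitem{KTW} T.~R. Kirkpatrick, D.~Thirumalai and P.~G. Wolynes. Scaling concepts for the dynamics of viscous liquids near an ideal glassy state. \emph{Phys. Rev. A} 40 (1989), 1045--1054.

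\bibitem{Ledoux} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{MP} M.~M\'ezard and G.~Parisi. Replica field theory for random manifolds. \emph{J. Phys. I} 1 (1991), 809--836.

\bibitem{NS} C.~M. Newman and D.~L. Stein. Ordering and broken symmetry in short-ranged spin glasses. \emph{J. Phys.: Condens. Matter} 15 (2003), R1319--R1364.

\bibitem{Pei1} Y.~R. Pei. Towards the spin-glass transition in finite dimensions via blue percolation. arXiv:2609.22301, 2026.

\bibitem{Pei2} Y.~R. Pei. Positive-temperature spin-glass order on the three-dimensional Migdal--Kadanoff lattice. arXiv:2609.38220, 2026.

\bibitem{Pitman} J.~Pitman. \emph{Combinatorial Stochastic Processes}. Lecture Notes in Mathematics 1875, Springer, 2006.

\bibitem{SWHW} J.~D. Stevenson, A.~M. Walczak, R.~W. Hall and P.~G. Wolynes. Constructing explicit magnetic analogies for the dynamics of glass forming liquids. \emph{J. Chem. Phys.} 129 (2008), 194505.

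\bibitem{TH} T.~Takahashi and K.~Hukushima. Evidence of one-step replica symmetry breaking in a three-dimensional Potts glass model. arXiv:1408.1495, 2014.

\bibitem{VKL} A.~Vijay, J.~Kim and J.~Y. Lee. Short-range vector spin glasses: Parisi hierarchies and real-space ultrametricity. arXiv:2610.12441, 2026.

\bibitem{YM} J.~Yeo and M.~A. Moore. Replica symmetry broken states of some glass models. arXiv:2308.14229, 2023.

\end{thebibliography}

\end{document}
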